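\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{conjecture}[proposition]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\mb}{\mathbf{m}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Proper holomorphic self-maps]{Proper holomorphic self-maps of smoothly bounded pseudoconvex domains}
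\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\Cb^n$, $n\ge2$, be a bounded pseudoconvex domain with smooth boundary. We prove that every proper holomorphic self-map of $\Omega$ which is smooth up to the boundary is an automorphism. In particular, if $\Omega$ satisfies Condition R, then all of its proper holomorphic self-maps are automorphisms. Nothing is assumed about the weakly pseudoconvex points. The method is to rescale along random backward orbits in the boundary and to compare the resulting half planes by means of the Chern-Moser connection.
\end{abstract}
\maketitle

\section{Introduction}

Every finite Blaschke product of positive degree is a proper holomorphic self-map of the unit disk. In higher dimensions there are similar maps on the polydisk, but none is known on a domain with smooth boundary. The first explanation for this was found by Alexander for the ball and extended by Pinchuk:

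\begin{theorem}\cite{A77,P78}
If $\Omega\subset\Cb^n$, $n\ge 2$, is a bounded strongly pseudoconvex domain, then every proper holomorphic map $\Omega\to\Omega$ is an automorphism.
\end{theorem}

Bedford and Bell allowed the Levi form to degenerate, at the price of analyticity:

\begin{theorem}\cite{BB82}
If $\Omega\subset\Cb^n$, $n\ge 2$, is a bounded pseudoconvex domain with real analytic boundary, then every proper holomorphic map $\Omega\to\Omega$ is an automorphism.
\end{theorem}

These results led to a well known problem, see for instance~\cite{O06,J15} and the survey~\cite{PSS17}.

\begin{conjecture}\label{conj}
Every proper holomorphic self-map of a bounded domain in $\Cb^n$, $n\ge2$, with $C^\infty$ boundary is an automorphism.
\end{conjecture}

Bedford and Bell stratify the weakly pseudoconvex points, which cannot be done in the smooth category. Much of the later work assumes some symmetry instead. Berteloot~\cite{B98} treated complete Reinhardt domains, Coupet, Pan, and Sukhov~\cite{CPS01} treated pseudoconvex quasi-circular domains of finite type in $\Cb^2$, and Janardhanan~\cite{J15} treated balanced domains of finite type with a plurisubharmonic defining function. The work closest to ours is that of Opshtein~\cite{O06,O08}, who studied the boundary dynamics of proper self-maps which are smooth on the closure of a pseudoconvex domain. He showed that in $\Cb^2$ the iterates of a non-injective one must leave every compact set, and that in any dimension they cannot accumulate at a strongly pseudoconvex point.

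We settle the problem for such maps, in every dimension.

\begin{theorem}\label{thm:main}
Suppose $\Omega\subset\Cb^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary. If $f:\Omega\to\Omega$ is a proper holomorphic map which extends to a $C^\infty$ map on $\overline\Omega$, then $f$ is an automorphism.
\end{theorem}

Recall that $\Omega$ satisfies \emph{Condition R} if its Bergman projection preserves $C^\infty(\overline\Omega)$. By theorems of Bell and Catlin~\cite{BC82} and Diederich and Forn{\ae}ss~\cite{DF82}, the smooth extension in Theorem~\ref{thm:main} then always exists.

\begin{corollary}
Conjecture~\ref{conj} is true for every pseudoconvex domain which satisfies Condition R.
\end{corollary}

\begin{remark}\
\begin{enumerate}
\item Condition R holds, for example, if $\Omega$ has a defining function which is plurisubharmonic on the boundary~\cite{BS91}, has property (P)~\cite{C84}, or has transverse symmetries~\cite{B82}.
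\item In Theorem~\ref{thm:main} the boundary may contain points of infinite type, Levi flat open sets, or annuli like the one in the worm domain.
\item We do not treat non-pseudoconvex domains, and we do not address the separate question of whether proper maps extend smoothly when Condition R fails.
\end{enumerate}
\end{remark}

\section{Outline of the proof of Theorem~\ref{thm:main}}

\subsection{Hyperbolic automorphisms and hyperbolic orbits}
Our strategy comes from A.~Zimmer's work~\cite{Z17} on automorphism groups of smoothly bounded convex domains. To avoid any assumption on the type, he first uses global dynamics to find a hyperbolic automorphism. He shows that its orbit follows a normal line, and only then rescales. Along a normal line, $C^1$ regularity is enough to produce a half plane in the limit.

The Kobayashi distance estimates of~\cite{Z17} require convexity, so we use the strategy and not the theorems. A non-injective map has many backward orbits in $\partial\Omega$, and we show that most of them behave like the orbit of a hyperbolic automorphism.

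\subsection{The main steps}
Suppose $f$ has degree $D\ge2$.
\begin{enumerate}
\item Along a random backward orbit, $f$ expands the normal direction faster than the complex tangential directions (Section~\ref{sec:hyp}).
\item Rescaling along such an orbit turns complex normal lines into a holomorphic half plane attached to $\partial\Omega$ (Section~\ref{sec:rescale}).
\item Over strongly pseudoconvex points, the edge of this half plane solves the differential equation for orbits of infinitesimal CR automorphisms. The law of the initial condition is invariant under parallel transport (Sections~\ref{sec:branches} and~\ref{sec:killing}).
\item A holonomy argument then shows that one half plane lifts through nearly $D^k$ points in a fiber of $f^k$ (Section~\ref{sec:same}).
\item Following these lifts inward gives a very large fiber of $f^k$ far from the boundary, which is impossible (Sections~\ref{sec:fibers} and~\ref{sec:proof}).
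\end{enumerate}

\subsection{Other sources}
The transformation rule for the Levi determinant is used as in~\cite{BB82}, and entropy and the dilation of the Levi form appear in~\cite{O06}. Steps (1) and (2) follow the pattern of Pesin theory, with the hyperbolic times of Pliss~\cite{P72} and random inverse branches as in~\cite{BD99}. Replacing smooth functions by polynomials at exponentially small scales is Yomdin's idea~\cite{Y87}. Lemma~\ref{lem:logder} is modeled on Nevanlinna's lemma on the logarithmic derivative, and Lemma~\ref{lem:alpha} is a quantitative form of a lemma of Boas and Straube~\cite{BS93}. The principle that dynamics creates local symmetries of a rigid structure is due to Gromov~\cite{G88}.

\section{Preliminaries}

For the rest of the paper $\Omega$ and $f$ are as in Theorem~\ref{thm:main}, and we assume for a contradiction that $f$ has degree $D\ge2$.

\subsection{Notations}
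\begin{enumerate}
\item Let $\delta(z)=\dist(z,\partial\Omega)$ and $\Omega_t=\{z\in\Omega:\delta(z)>t\}$.
\item Let $I$ be the complex structure and $d^cu=-du\circ I$. Fix a defining function $r$ with $|\operatorname{grad} r|=1$ on $\partial\Omega$. On $\partial\Omega$ put $\theta=d^cr$, $\Hc=\ker\theta$, and $N=I\operatorname{grad}r$. Then $\theta(N)=1$ and $iN$ is the inward unit normal.
\item The Levi form is $L(v)=d\theta(v,Iv)\ge0$ for $v\in\Hc$. Let $\mu=\Lambda\,dA$ be the probability measure proportional to $\theta\wedge(d\theta)^{n-1}$, where $dA$ is surface measure. The set of strongly pseudoconvex points is $S=\{\Lambda>0\}$.
\item Extend $f$ to a compactly supported smooth map of $\Cb^n$ and let $J_k=\det(\partial f^k/\partial z)$. Each derivative of $f^k$ is bounded by $e^{Ck}$, with $C$ depending on its order.
\item Constants $C,c>0$, and those implied by $\lesssim$ and $\asymp$, do not depend on the number of iterations or on the orbit. A quantity is $e^{o(K)}$ if it is $\lesssim e^{\epsilon K}$ for every $\epsilon>0$.
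\end{enumerate}

If $V$ is a section of $\Hc$, then $L(V)$ is a non-negative smooth function, and so
\begin{equation}\label{eq:sqrt}
L(V)^{1/2}\text{ is Lipschitz with constant }\lesssim\|V\|_{C^2}.
\end{equation}

\subsection{The boundary map}
Near each boundary point there is a defining function $r'$ with $-(-r')^{2/3}$ plurisubharmonic~\cite{DF77}. As in~\cite{F78}, the Hopf lemma shows that $r\circ f$ does not vanish to second order. So $r\circ f=hr$ on $\overline\Omega$ with $h$ smooth and positive. Write $r\circ f^k=h_kr$. On $\partial\Omega$ we get
\begin{equation}\label{eq:levi}
(f^k)^*\theta=h_k\theta,\qquad L(df^kv)=h_kL(v),\qquad(\Lambda\circ f^k)|J_k|^2=h_k^{n+1}\Lambda .
\end{equation}
Moreover $df(\Hc)\subset\Hc$, and $b:=df(N)-hN$ takes values in $\Hc$.

In particular $f(S)\subset S$ and $J_k\ne0$ on $S$. Where $J_k=0$, the real rank of $f^k|_{\partial\Omega}$ is at most $2n-3$. So its set $\Sigma_k$ of critical values has Hausdorff dimension at most $2n-3$, by~\cite[3.4.3]{F69}. Over $S\setminus\Sigma_k$ the map $f^k$ is a $D^k$-sheeted covering whose total space lies in $S$.

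\subsection{Random backward orbits}
A \emph{backward orbit} is a sequence $\hat y=(y_0,y_1,\dots)$ in $\partial\Omega$ with $f(y_{j+1})=y_j$. Put $\hat y_k=(y_k,y_{k+1},\dots)$ and $H_k=h_k(y_k)$.

Choose $y_0$ with law $\mu$, and then choose each $y_{j+1}$ uniformly among the $D$ preimages of $y_j$. This defines a probability $\Pb$ with expectation $\Eb$. Since $(f^k)^*\mu=h_k^n\mu$,
\begin{equation}\label{eq:law}
y_k\text{ has law }D^{-k}h_k^n\Lambda\,dA,\qquad\text{and so}\qquad\Eb[H_k^{-n}]=D^{-k}.
\end{equation}
By \eqref{eq:levi} and \eqref{eq:law}, we can fix $A_0>0$ so that
\begin{equation}\label{eq:lower}
\Pb\big(\Lambda(y_k)<e^{-A_0k}\text{ or }|J_k(y_k)|<e^{-A_0k}\big)\lesssim (eD)^{-k}.
\end{equation}

\subsection{Polynomials}
Let $p\ne0$ be a complex valued polynomial of degree at most $M$ on a real ball or cube $U$. We use three facts, with constants depending only on $M$ and $\dim U$.
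\begin{enumerate}
\item[(P1)] The set $\{|p|\le s\sup_U|p|\}$ has measure at most $Cs^{1/M}|U|$. This is the Remez inequality~\cite{BG73}.
\item[(P2)] If $U$ is an interval, then $\int_U|p'|/(|p|+s)\le C\log(2+\sup_U|p|/s)$. Indeed, the real and imaginary parts have at most $M$ monotone pieces.
\item[(P3)] If $p$ is real, then $\{p>0\}\cap U$ has at most $C$ components~\cite{M64}.
\end{enumerate}

\subsection{Infinitesimal CR automorphisms}
A real function $u$ on $S$ determines a contact vector field $X_u$ by $\theta(X_u)=u$ and $d\theta(X_u,\cdot)|_{\Hc}=-du|_{\Hc}$. It is an infinitesimal CR automorphism when $\Lie_{X_u}I=0$ on $\Hc$. We need the prolongation of this equation given by the Cartan connection of~\cite{CM74}, in the form worked out by \v{C}ap~\cite[Sections 3 and 4]{C08}.

\begin{theorem}\label{thm:CM}
There exist a finite rank real vector bundle $\Ac\to S$ with a linear connection $\nabla$, a bundle map $\pi:\Ac\to TS$, and linear differential operators $\mathsf P,\mathsf Q$ with smooth coefficients, so that for every real function $u$ the section $\mathsf Pu$ of $\Ac$ satisfies
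\begin{align*}
\pi(\mathsf Pu)=X_u\qquad\text{and}\qquad\nabla(\mathsf Pu)=\mathsf Q(\Lie_{X_u}I).
\end{align*}
\end{theorem}

Here $\Ac$ is the adjoint tractor bundle and $\mathsf P,\mathsf Q$ are splitting operators. The second identity says that the infinitesimal change of the Cartan connection is a linear differential expression in the infinitesimal change of the CR structure.

The \emph{orbit} of $s_0\in\Ac_y$ is the germ of the curve $\gamma$ determined by
\begin{equation}\label{eq:ode}
\dot\gamma=\pi s,\qquad\nabla_{\dot\gamma}s=0,\qquad(\gamma(0),s(0))=(y,s_0).
\end{equation}

\section{Finding hyperbolic orbits}\label{sec:hyp}

On $\partial\Omega$ define
\begin{align*}
\beta_k=\max\big\{1,\ h_k^{1/2},\ \|df^k|_{\Hc}\|\big\}\qquad\text{and}\qquad G=\log(h/\beta_1)-2.
\end{align*}
The function $G$ is Lipschitz. Along a backward orbit put $G_j=G(y_1)+\dots+G(y_j)$.

\begin{definition}
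A finite or infinite backward orbit is \emph{hyperbolic} if $G_j\ge0$ for all $j$. An integer $k$ is a \emph{hyperbolic time} of $\hat y$ if $\hat y_k$ is hyperbolic.
\end{definition}

\begin{proposition}\label{prop:hyp}
After replacing $f$ by an iterate, $\Pb(G_j<j)\lesssim e^{-cj}$. Moreover, almost every backward orbit has infinitely many hyperbolic times, and
\begin{align*}
\limsup_{k\to\infty}\Pb(k\text{ is a hyperbolic time})>0.
\end{align*}
\end{proposition}

For a continuous function $\phi$ with compact support in $\partial\Omega\cap\{J_1\neq0\}$, the function $\Lc\phi(y)=D^{-1}\sum_{f(x)=y}\phi(x)$ is continuous. Let $\mathcal M$ be the set of $f$-invariant probability measures $\nu$ on $\partial\Omega$ with $\int\log|J_1|\,d\nu\ge-A_0$ and $\int\Lc\phi\,d\nu=\int\phi\,d\nu$ for all such $\phi$. This set is compact.

We will use the standard fact that a subadditive cocycle $(a_m)$ of continuous functions satisfies
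\begin{equation}\label{eq:subadd}
a_q\le\frac1m\sum_{i<q}a_m\circ f^i+C_m\qquad\text{for all }q.
\end{equation}

\begin{lemma}\label{lem:exponents}
If $\nu\in\mathcal M$, then $\nu$-almost everywhere
\begin{align*}
\chi_0:=\lim\frac1k\log h_k\ge\frac{\log D}{2n-1}\qquad\text{and}\qquad\lim\frac1k\log\beta_k\le\frac23\chi_0.
\end{align*}
\end{lemma}

\begin{proof}
Let $\chi=\lim\frac1k\log^+\|df^k\|$ and $\chi_{\Hc}=\lim\frac1k\log^+\|df^k|_{\Hc}\|$. The conditional measures of $\nu$ on the fibers of $f$ are uniform on $D$ points. The same holds for the normalized restriction of $\nu$ to any invariant set of positive measure, so each such restriction has entropy at least $\log D$, see~\cite{R67}. Entropy is at most the integral of the sum of the positive exponents~\cite{R78}. Hence $\chi\ge\log D/(2n-1)$ almost everywhere.

It remains to show that $\chi_{\Hc}\le2\chi/3$ and $\chi_0=\chi$. For this we may pass to an ergodic component. Fix a typical point $x$ and $0<\epsilon<\chi/10$. Apply \eqref{eq:subadd} on $\overline\Omega$ to $\log^+\|df^m\|$ with $m$ large, and use Birkhoff's theorem. This gives $\eta>0$ so that for large $k$ and $0\le i\le j\le k$,
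\begin{equation}\label{eq:window}
\|df^{j-i}(f^ix')\|\le e^{\chi(j-i)+3\epsilon k}
\end{equation}
whenever the orbit of $x'\in\overline\Omega$ stays $\eta$-close to that of $x$ before time $j$.

Put $t=e^{-4\chi k/3}$. By induction on $j$, the estimate \eqref{eq:window} applies to every point of the segment from $x$ to $x+itN$. The chain rule then gives $\|d^2f^k\|\lesssim e^{(2\chi+9\epsilon)k}$ on this segment. If $v\in\Hc_x$ is a unit vector, then $\Omega$ contains the disk with center $x+itN$, direction $v$, and radius $c\sqrt t$. By the Cauchy estimate,
\begin{align*}
|df^k_xv|\lesssim t^{-1/2}+te^{(2\chi+9\epsilon)k}\lesssim e^{(2\chi/3+9\epsilon)k}.
\end{align*}
So $\chi_{\Hc}\le2\chi/3$. Finally,
\begin{align*}
df^k_x(N)=h_k(x)N+\sum_{j<k}h_j(x)\,df^{k-j-1}\big(b(f^jx)\big).
\end{align*}
With the analogue of \eqref{eq:window} for $df|_{\Hc}$ this gives $\chi=\max\{\chi_0,\chi_{\Hc}\}=\chi_0$.
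\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
The cocycle $a_m=\log(\beta_m/h_m)$ is subadditive, so the continuous functions $\nu\mapsto\frac1m\int a_m\,d\nu$ on $\mathcal M$ decrease along powers of two. By Lemma~\ref{lem:exponents} and compactness, there is an $m$ with $\int a_m\,d\nu<-1$ for all $\nu\in\mathcal M$.

The probability measures with $\int a_m\,d\nu\ge-1$ form a compact set disjoint from $\mathcal M$. It is therefore covered by finitely many open sets of the form
\begin{align*}
\Big|\int(\psi\circ f-\psi)\,d\nu\Big|>\eta,\quad\Big|\int(\Lc\phi-\phi)\,d\nu\Big|>\eta,\quad\text{or}\quad\int\log|J_1|\,d\nu<-A_0,
\end{align*}
with $\psi$ continuous and $\eta>0$. Consider the uniform measure on $y_1,\dots,y_j$. For large $j$ it lies in no set of the first kind. It lies in the others with exponentially small probability, by Azuma's inequality for the martingale $\sum_i(\phi(y_{i+1})-\Lc\phi(y_i))$ and by \eqref{eq:lower}. So $\sum_{i=1}^ja_m(y_i)<-j$ outside a set of probability $\lesssim e^{-cj}$. By \eqref{eq:subadd}, the first assertion holds for $f^q$ once $q/m-C_m\ge3$.

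Now almost surely $G_j\ge j$ for large $j$. The non-decreasing sequence $\min_{j\ge k}G_j$ increases only at hyperbolic times $k$, and then by at most $\max G$. So the hyperbolic times have lower density at least $1/\max G$. Fatou's lemma gives the last assertion.
\end{proof}

From now on $f$ denotes this iterate, and all earlier notation refers to it.

\section{Rescaling along a hyperbolic orbit}\label{sec:rescale}

Given a backward orbit, consider the images of the complex normal lines:
\begin{align*}
\sigma_K(\zeta)=f^K\big(y_K+\zeta N(y_K)/H_K\big).
\end{align*}

\begin{proposition}\label{prop:rescale}
There exist $\rho>0$ and constants $C_l$ with the following properties.
\begin{enumerate}
\item If $(y_0,\dots,y_K)$ is hyperbolic, then $\|d^lf^{K-j}\|\le C_le^{-j}H_K^l$ on the ball $B(y_K,\rho/H_K)$, for all $l\ge1$ and $0\le j\le K$.
\item If $\hat y$ is hyperbolic, then on $\{|\zeta|\le\rho\}$ the maps $\sigma_K$ converge to a map $\sigma_{\hat y}$, and
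\begin{align*}
|\sigma_K-\sigma_{\hat y}|\lesssim e^{-K},\qquad|r(\sigma_{\hat y}(\zeta))+\operatorname{Im}\zeta|\lesssim|\zeta|^2.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W_j=e^j\beta_1(y_1)\cdots\beta_1(y_j)$. Since $G_j\ge0$ and $\beta_1^2\ge h$,
\begin{align*}
W_j\ge e^j,\qquad W_j/H_j\le e^{-j},\qquad H_j/W_j^2\le e^{-2j}.
\end{align*}
Choose unitary maps $U_j:\Cb^{n-1}\to\Hc_{y_j}$ and define
\begin{align*}
A_j(\zeta,w)=y_j+\zeta N(y_j)/H_j+U_jw/W_j,\qquad F_j=A_{j-1}^{-1}\circ f\circ A_j.
\end{align*}
Then $F_j(0)=0$. Since $df(N)=hN+b$, the derivative of $F_j$ at $0$ is
\begin{align*}
(\zeta,w)\mapsto\big(\zeta,\ M_jw+O(e^{-j})\zeta\big),\qquad\|M_j\|\le1.
\end{align*}
Its derivatives of any order $l\ge2$ are $\lesssim H_{j-1}/W_j^l\lesssim e^{-j}$.

Thus $F_j$ is $(1+Ce^{-j})$-Lipschitz on the unit ball. As $\sum e^{-j}<\infty$, there is $\rho>0$ so that all the compositions $F_{j+1}\circ\dots\circ F_K$ map $B(0,2\rho)$ into the unit ball. By the chain rule and induction on $l$, they are uniformly bounded there in $C^l$. Since $\|dA_j\|\le e^{-j}$ and $\|dA_K^{-1}\|=H_K$, this proves (1).

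Next, $\sigma_K(\zeta)=A_0F_1\cdots F_K(\zeta,0)$ and $F_{K+1}(\zeta,0)=(\zeta,0)+O(e^{-K})$. This gives the convergence. The last estimate holds because $\sigma_K$ is bounded in $C^2$, and its derivative at $0$ is complex linear and sends $1$ into $N+\Hc$.
\end{proof}

If $\hat y$ has infinitely many hyperbolic times, then applying (2) at these times shows that $\sigma_K$ converges on all of $\Cb$. The limit $\sigma_{\hat y}$ is continuous, is holomorphic on the upper half plane, and satisfies
\begin{equation}\label{eq:equiv}
f^k(\sigma_{\hat y_k}(\zeta))=\sigma_{\hat y}(H_k\zeta).
\end{equation}
We call $\sigma_{\hat y}$ the \emph{half plane} of $\hat y$.

\section{The behavior of inverse branches}\label{sec:branches}

The critical values of the iterates may be dense in $S$, so inverse branches need not exist on balls of a fixed size. The purpose of this section is to show that their derivatives are nevertheless subexponential with high probability.

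Fix a large $K$ and regard $y_0,\dots,y_K$ as functions of $x=y_K$. Where $J_K\ne0$, which is almost everywhere, $y=y_0$ is a local coordinate on $\overline\Omega$. We write $y_j=g_j(y)$. \emph{In this section and the next, norms and derivatives are taken in the coordinate $y$, unless stated otherwise.} In this coordinate the law of $x$ is locally $D^{-K}\mu$.

Let $\nabla_b$ denote the gradient along $\Hc$. Let $B$ denote any relatively compact open subset of $S$, and $\Eb_B$ the expectation restricted to the event $y\in B$. Constants may depend on $B$. Finally put
\begin{align*}
Y=Y_K=df^K_x(N)/H_K,\qquad\text{so that }\theta(Y)=1.
\end{align*}

\subsection{An energy estimate}
The vector $Y_{j+1}-Y_j$ is $H_j^{-1}df^j(v)$ for a bounded vector $v\in\Hc_{y_j}$. By \eqref{eq:levi} its length is $\lesssim H_j^{-1/2}$ when $y\in B$. By \eqref{eq:law}, $\Eb[H_j^{-1}]\le D^{-j/n}$. Summing over $j$ gives
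\begin{equation}\label{eq:Y}
\Eb_B|Y|^2\lesssim1.
\end{equation}
Write $\Delta u$ for the trace of $dd^cu$ on $\Hc$ with respect to the Levi form.

\begin{lemma}\label{lem:energy}
Suppose $u\ge1$ is smooth on $\overline\Omega$ and plurisubharmonic as a function of $x$. If $\chi$ is a Lipschitz function of $x\in\partial\Omega$ supported in $\{y\in B\}$, then
\begin{align*}
\Eb[\chi^2\Delta(u^2)]\lesssim\Eb\big[u^2|\nabla_b\chi|^2+\chi^2u^2|Y|^2+\chi^2u\,|d^cu(Y)|\big].
\end{align*}
In particular, $\Eb_B|\nabla_bg_j|^2\lesssim1$ for all $j$.
\end{lemma}

\begin{proof}
Let $\Theta=(f^K)^*\theta$ and $\omega=\Theta\wedge(d\Theta)^{n-2}$. By Stokes' theorem on $\partial\Omega$,
\begin{align*}
\int\chi^2dd^c(u^2)\wedge\omega=\int\chi^2d^c(u^2)\wedge(d\Theta)^{n-1}-2\int\chi\,d\chi\wedge d^c(u^2)\wedge\omega.
\end{align*}
The law of $x$ is proportional to $\Theta\wedge(d\Theta)^{n-1}$. So if $R$ is the Reeb field of $\theta$ in the coordinate $y$, then
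\begin{align*}
\Eb[\chi^2\Delta(u^2)]\lesssim\Eb\big[\chi^2u|d^cu(R)|+|\chi|u|\nabla_b\chi||\nabla_bu|\big].
\end{align*}
The vector $R-Y$ lies in $\Hc$ and has length $\lesssim|Y|$. Since $|\nabla_bu|^2\lesssim\Delta(u^2)$, the terms containing $\nabla_bu$ can be absorbed into the left side.

For the last assertion take $K=j$, let $\chi$ be a fixed cutoff function of $y$, and let $u$ be a real coordinate of $x$ plus a constant. Then $|d^cu(Y)|\lesssim H_j^{-1}$, and \eqref{eq:Y} applies.
\end{proof}

\subsection{Logarithmic derivatives}
Call $x$ \emph{regular} if $G_j\ge0$ for $\sqrt K\le j\le K$. Then $H_K\ge e^{2K}$. The function
\begin{align*}
\varphi=\prod_{\sqrt K\le j\le K}\min\{1,\max\{G_j,0\}\}
\end{align*}
is supported on regular points. By Proposition~\ref{prop:hyp} and Lemma~\ref{lem:energy},
\begin{equation}\label{eq:phi}
\Pb(\varphi\ne1)\lesssim e^{-c\sqrt K},\qquad\Eb_B|\nabla_b\varphi|^2\lesssim K^4,\qquad\Eb_B|\nabla_b\varphi|\to0.
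\end{equation}

Call a function $F$ of $x$ \emph{admissible} if it is a fixed polynomial in the components of $f^K$ and $f^i$, for some $i\le K$, and in their holomorphic $x$-derivatives. All estimates below are uniform in $i$.

\begin{lemma}\label{lem:poly}
Let $F$ be admissible and $\epsilon,A>0$. There is $M$ so that the following holds for large $K$. Take a segment of an integral curve of $N$ which contains a regular point $x$ and has length at most $2e^{-\epsilon K}/H_K$, and parametrize it by $[0,1]$. Then $h_K\asymp H_K$ on the segment, and $F$ and $\Lambda$ are within $e^{-AK}$ in $C^1$ of polynomials of degree at most $M$.
\end{lemma}

\begin{proof}
The minimum of $G_0=0,G_1,\dots,G_K$ is attained at some $j_0\le\sqrt K$, and then $(y_{j_0},\dots,y_K)$ is hyperbolic. By Proposition~\ref{prop:rescale}, on the ball of radius $\rho e^{-C\sqrt K}/H_K$ about $x$, the $x$-derivatives of order $l$ of each $f^i$ are $\lesssim e^{C_l\sqrt K}H_K^l$. So the first $K$ images of the segment have length at most $e^{-\epsilon K/2}$, which gives $h_K\asymp H_K$. The Taylor remainder of order $M$ is $\lesssim e^{C_M\sqrt K+CK-M\epsilon K}$, with $C$ independent of $M$.
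\end{proof}

\begin{lemma}\label{lem:logder}
Let $F$ be admissible, $A>0$, and $q_F=|F|+e^{-AK}$. Then
\begin{align*}
\Eb\big[\varphi\,|YF|/q_F\big]=e^{o(K)}\qquad\text{and}\qquad\Eb_B\big[\varphi^2|\nabla_bF|^2/q_F^2\big]=e^{o(K)}.
\end{align*}
\end{lemma}

\begin{proof}
In the variable $x$ we have $YF=NF/h_K$. The first integrand is at most $e^{CK}$. So by \eqref{eq:law} we may discard the points with $\Lambda(x)<e^{-A_1K}$, where $A_1$ is a large constant. Split the remaining regular points into $O(K)$ sets on which $H\le h_K<2H$, with $H$ a power of two.

Fix $H$ and $\epsilon$. Cover $\partial\Omega$ by finitely many flow boxes of $N$, and cut the flow lines into segments of length $\ell=e^{-\epsilon K}/H$. Consider a segment which meets our set. By Lemma~\ref{lem:poly} and (P1), the maximum of the density $h_K^n\Lambda$ on it is $\lesssim$ its mean. By Lemma~\ref{lem:poly} and (P2), $\int|NF|/q_F\lesssim K$ on it. So the segment contributes at most $CK/(H\ell)=CKe^{\epsilon K}$ times its mass. Summing proves the first estimate.

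For the second, let $u=1+\log(1+e^{2AK}|F|^2)$. Then
\begin{align*}
u\lesssim K,\qquad|d^cu(Y)|\lesssim|YF|/q_F,\qquad|\nabla_bF|^2/q_F^2\lesssim|\nabla_bu|^2+\Delta u\lesssim\Delta(u^2).
\end{align*}
Apply Lemma~\ref{lem:energy} with $\chi$ equal to $\varphi$ times a cutoff function of $y$, and use \eqref{eq:Y}, \eqref{eq:phi}, and the first estimate.
\end{proof}

\subsection{Tame points}
Fix $l\ge1$ and $\epsilon>0$. For $t\ge1$, call $x$ \emph{$t$-tame} if
\begin{align*}
|J_K(x)|\ge e^{-A_0K}/t\qquad\text{and}\qquad|\partial^ag_j|\le te^{\epsilon K}\quad\text{for }|a|\le l,\ j\le K.
\end{align*}

\begin{proposition}\label{prop:tame}\
\begin{enumerate}
\item $\Eb_B[\varphi\cdot\mathbf 1_{\{x\text{ is not $1$-tame}\}}]\lesssim e^{-cK}$.
\item There is a Lipschitz function $\psi:\partial\Omega\to[0,1]$, supported on regular $K^2$-tame points, which equals $1$ at each $K$-tame point where $\varphi=1$, and satisfies
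\begin{align*}
\Eb_B[1-\psi]\to0,\qquad\Eb_B[\psi|\nabla_b\psi|]\to0,\qquad\Eb_B|\nabla_b\psi|^2=e^{o(K)}.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
By Cramer's rule and induction, each component of $\partial^ag_j$ has the form $F/J_K^{2|a|}$ with $F$ admissible. Together with $J_K$ this gives $O(K)$ admissible functions. Take $A=2l(A_0+1)$.

Since $F$ is holomorphic, its full gradient satisfies $|\partial F|\lesssim|YF|+|Y||\nabla_bF|$. So Lemma~\ref{lem:logder} and \eqref{eq:Y} give $\Eb_B[\varphi|\partial F|/q_F]=e^{o(K)}$. Now use Markov's inequality and \eqref{eq:lower}. Outside a set of exponentially small $\varphi$-weighted probability, $|J_K|\ge e^{-A_0K}$ and $|\partial F|\le e^{\epsilon K/2l}q_F$ for all of our functions. At such points
\begin{align*}
\big|\partial(F/J_K^{2|a|})\big|\lesssim e^{\epsilon K/2l}\big(|F/J_K^{2|a|}|+1\big).
\end{align*}
Since $g_j$ is bounded, induction on $|a|$ proves (1).

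At $K^2$-tame points we have $e^{-AK}\le|J_K|^{2|a|}$ and $q_{J_K}\le2|J_K|$, when $K$ is large. So we can form a product $\tilde\psi$ of uniformly Lipschitz cutoff functions of the quantities $\log|J_K|$ and $\log(q_F/|J_K|^{2|a|})$, which is $1$ on the $K$-tame points and is supported on $K^2$-tame points. Then $|\nabla_b\tilde\psi|\lesssim\sum_F|\nabla_bF|/q_F$, and this gradient vanishes at $1$-tame points. By Lemma~\ref{lem:logder}, part (1), and the Cauchy-Schwarz inequality,
\begin{align*}
\Eb_B[\varphi^2|\nabla_b\tilde\psi|^2]=e^{o(K)}\qquad\text{and}\qquad\Eb_B[\varphi^2|\nabla_b\tilde\psi|]\to0.
\end{align*}
By \eqref{eq:phi}, $\psi=\varphi\tilde\psi$ has the required properties.
\end{proof}

\section{Finding infinitesimal automorphisms}\label{sec:killing}

We now show that a multiple of $Y$ is very nearly an infinitesimal automorphism. The multiple is only defined locally and up to a constant, so the limiting object lives in the projectivization $P(\Ac)$.

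\begin{theorem}\label{thm:measure}
There is a probability measure $\mb$ on pairs $(\hat y,[s])$, where $[s]\in P(\Ac_{y_0})$, which has first marginal $\Pb$ and the following properties.
\begin{enumerate}
\item For each $k$, the conditional laws of $[s]$ given $y_k=x$ form a continuous family $(m_x)_{x\in S}$ of measures on $P(\Ac_{f^k(x)})$. If $\gamma$ is a smooth path in $S$ from $x$ to $x'$, then parallel transport along $f^k\circ\gamma$ takes $m_x$ to $m_{x'}$.
\item Almost surely $\theta(\pi s)\ne0$.
\item Normalize $s$ by $\theta(\pi s)=1$. Then almost surely $\sigma_{\hat y}(t)$ is the orbit of $s$ for small real $t$.
\end{enumerate}
\end{theorem}

\subsection{Approximate solutions}
Let $\alpha=-d\theta(N,\cdot)$, a fixed $1$-form on $\partial\Omega$.

\begin{lemma}\label{lem:alpha}
For $v,w\in\Hc$ we have $|d\alpha(v,w)|\lesssim(|v|+|w|)(L(v)^{1/2}+L(w)^{1/2})$.
\end{lemma}

\begin{proof}
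Extend $v,w$ to sections of $\Hc$ with $C^2$ norms $\lesssim|v|,|w|$. Since $d\alpha=-\Lie_Nd\theta$,
\begin{align*}
d\alpha(v,w)=-N(d\theta(v,w))+d\theta([N,v],w)+d\theta(v,[N,w]).
\end{align*}
The first term is controlled by \eqref{eq:sqrt}, because $2d\theta(v,w)=L(v)+L(w)-L(v+Iw)$. Next, $[N,v]-\alpha(v)N\in\Hc$, and likewise for $w$. The two $N$-components contribute $-\alpha(v)\alpha(w)+\alpha(w)\alpha(v)=0$. The $\Hc$-components are controlled by the Cauchy-Schwarz inequality for $L$.
\end{proof}

In the coordinate $y$ define
\begin{align*}
\kappa=g_K^*\alpha+\sum_{j=1}^Kd(\log h\circ g_j),\qquad T(w)=\pr[Y,Iw]-I\pr[Y,w]\quad(w\in\Hc),
\end{align*}
where $\pr$ is the projection onto $\Hc$ along $Y$. From $(f^K)^*d\theta=h_Kd\theta+dh_K\wedge\theta$ we get $d\theta(Y,\cdot)=-\kappa$ on $\Hc$. So at a point where $u=1$ and $du=\kappa$ we have $X_u=Y$. If $du=u\kappa$ holds to first order there, then also $\Lie_{X_u}I=T$.

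An \emph{error term} is a finite sum of products of a fixed smooth function on $S$, some derivatives of $\kappa$, and one derivative of $d\kappa$ or $T$. Derivatives of order zero are allowed.

\begin{lemma}\label{lem:error}
Given finitely many error terms $E$, we can choose $l$ and $\epsilon$ in Proposition~\ref{prop:tame} so that $\Eb_B[\psi^2|E|]\to0$.
\end{lemma}

\begin{proof}
If $w\in\Hc$, then $L(dg_Kw)=L(w)/H_K$. Also $dg_K(Y)=N/H_K$. Since $d\kappa=g_K^*d\alpha$, Lemma~\ref{lem:alpha} gives $|d\kappa|\lesssim H_K^{-1/2}|dg_K||Y|$. Further, $T=H_K^{-1}\,df^K\circ T_0\circ dg_K$, where $T_0$ is the endomorphism of $\Hc$ defined in the same way from $N$. So \eqref{eq:levi} gives $|T|\lesssim H_K^{-1/2}|dg_K|$.

Let $u_0$ be a component of $d\kappa$ or $T$. On the support of $\psi$ we have $|u_0|\lesssim e^{-K+C\epsilon K}$, and the derivatives of $u_0$ of order at most $l-2$ are $\lesssim e^{C\epsilon K}$. Here $C$ depends only on $l$. Put $u_p=X_pu_{p-1}$, where the $X_p$ are fixed sections of $\Hc$, and let $\chi$ be $\psi$ times a cutoff function of $y$. The support of $\chi$ avoids the critical points, so we may integrate by parts:
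\begin{align*}
\Eb[\chi^2u_p^2]&=-\Eb\big[\chi u_{p-1}\,(\chi X_pu_p+2u_pX_p\chi+\chi u_p\Div_\mu X_p)\big]\\
&\le e^{C\epsilon K}e^{o(K)}\,\Eb[\chi^2u_{p-1}^2]^{1/2}
\end{align*}
for $p\le l-3$. If $\epsilon$ is small in terms of $l$, then by induction all of these quantities decay exponentially, at a rate which beats any given number of factors $e^{C\epsilon K}$. Since $\Hc$ and its brackets span $TS$, every derivative is a combination of iterated derivatives along $\Hc$. So it suffices to take $l$ large and then $\epsilon$ small.
\end{proof}

Write the operator of Theorem~\ref{thm:CM} in local real coordinates as $\mathsf P=\sum\mathsf P_a\partial^a$. Replace each $\partial_i$ by $\partial_i+\kappa_i$, in a fixed order, and apply the result to the constant function $1$. Patching with a partition of unity gives $s_K\in\Ac_y$. Since $[\partial_i+\kappa_i,\partial_j+\kappa_j]=(d\kappa)_{ij}$, every identity between linear differential operators survives this substitution up to error terms. In particular $\pi s_K=Y$, and
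\begin{equation}\label{eq:parallel}
(\nabla+\kappa)s_K\quad\text{and}\quad R^\nabla s_K\quad\text{are error terms},
\end{equation}
where $R^\nabla$ is the curvature of $\nabla$. Notice that $|s_K|\gtrsim1$ over $B$. Only finitely many error terms will occur, and we fix $l,\epsilon$ accordingly.

\subsection{Proof of Theorem~\ref{thm:measure}}
Let $\mb$ be a weak limit of the laws of $(\hat y,[s_K])$ along a subsequence. It exists because the first marginal is fixed and the fibers are compact.

\emph{Part (1).} Let $\Phi$ be a compactly supported smooth function on the bundle $P((f^k)^*\Ac)\to S$. Let $X$ be a section of $\Hc$ over $S$. Lift it by $f^k$, and then by the connection, to a vector field $\hat X$ on this bundle. Integration by parts gives
\begin{align*}
\Eb\big[\psi^2\big(X(\Phi(y_k,[s_K]))+\Phi\Div_\mu X\big)\big]=-2\Eb[\psi\,\Phi\,X\psi]\to0.
\end{align*}
By \eqref{eq:parallel} and Lemma~\ref{lem:error}, it follows that $\int(\hat X\Phi+\Phi\Div_\mu X)\,d\mb=0$. That is,
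\begin{equation}\label{eq:transport}
X\int\Phi\,dm_x=\int\hat X\Phi\,dm_x
\end{equation}
as distributions on $S$. So all iterated derivatives of $\int\Phi\,dm_x$ along $\Hc$ are bounded, and this function is smooth. Hence the $m_x$ can be chosen to depend continuously on $x$.

By \eqref{eq:parallel}, $R^\nabla s=0$ on the support of $m_x$. So \eqref{eq:transport} passes to brackets, and thus holds for every vector field $X$. This says that $m_x$ is parallel.

\emph{Part (2).} Let $\lambda=\theta\circ\pi$, a section of $\Ac^*$. For a word $w=X_1\cdots X_p$ in a local frame of $\Hc$, let $\lambda_w=\nabla_{X_1}\cdots\nabla_{X_p}\lambda$. Since $\lambda(s_K)=1$, equation \eqref{eq:parallel} gives
\begin{align*}
\lambda_w(s_K)=(X_1+\kappa(X_1))\cdots(X_p+\kappa(X_p))1+\text{error term}.
\end{align*}
The operator $\mathsf P$ is a combination of finitely many words. So $|s_K|\lesssim\sum_w|\lambda_w(s_K)|$ up to an error term. Hence, almost surely, some $\lambda_w(s)$ is non-zero.

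On the other hand, the set $\{\lambda_w(s)=0,\ \lambda_{Xw}(s)\ne0\}\subset P(\Ac)$ meets each trajectory of $\hat X$ in a countable set. By (1), the flow of $\hat X$ preserves null sets, so this set is null. By induction, all the $\lambda_w(s)$ vanish almost everywhere on $\{\lambda(s)=0\}$. This proves (2). It follows that $s_K$ is bounded in probability along our subsequence.

\emph{Part (3).} Fix $B'\Subset B$ and $j_*\geq1$. Let $\mathcal U$ be the event that $y_0\in B'$, that $G_j\ge j$ for all $j\ge j_*$, and that $y_K$ is $1$-tame. Its probability is close to $1$ when $B'$, $j_*$, and $K$ are large. Let
\begin{align*}
x_t=\exp(tN/H_K)(y_K)\qquad\text{and}\qquad\gamma_K(t)=f^K(x_t).
\end{align*}
On $\mathcal U$ there is a hyperbolic time which is at most $j_*$. So Proposition~\ref{prop:rescale} gives $\tau>0$ so that, for $|t|\le\tau$ and large $K$,
\begin{align*}
|f^{K-j}(x_t)-y_j|\lesssim e^{-j},\quad\gamma_K(t)\in B,\quad|\dot\gamma_K|\lesssim1,\quad\gamma_K(t)\to\sigma_{\hat y}(t).
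\end{align*}
Hence $h_K(x_t)\asymp H_K$ and $\varphi(x_t)=1$.

By tameness and \eqref{eq:levi}, each unit vector $v\in\Hc_{y_K}$ has $L(v)^{1/2}\gtrsim H_K^{-1/2}e^{-\epsilon K}$. This is much larger than $|x_t-y_K|$. So \eqref{eq:sqrt} gives $\Lambda(x_t)\asymp\Lambda(y_K)$, and then $|J_K(x_t)|\asymp|J_K(y_K)|$. In particular the density \eqref{eq:law} is comparable at $x_t$ and $y_K$. Changing variables along the flow lines of $N$, we get
\begin{equation}\label{eq:flow}
\Eb\Big[\mathbf 1_{\mathcal U}\int_{-\tau}^\tau w(x_t)\,dt\Big]\lesssim\Eb_B[w(y_K)]
\end{equation}
for every function $w\ge0$.

By \eqref{eq:flow} and Proposition~\ref{prop:tame}(1), outside a subset of $\mathcal U$ of probability $o(1)$, the set of $t$ for which $x_t$ is not $1$-tame has length less than $\frac12e^{-cK/2}$. Recall that the components of $\partial^ag_j$ are $F/J_K^{2|a|}$ with $F$ admissible. Apply Lemma~\ref{lem:poly} and (P1) to $F$ on each $t$-interval of length $e^{-cK/2}$. This shows that every $x_t$ is $K$-tame. So $\psi(x_t)=1$ for all $|t|\le\tau$.

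Now put $u(t)=h_K(x_t)/H_K$ and $s(t)=u(t)s_K(x_t)$. Then $\dot\gamma_K=\pi s(t)$. Since $\alpha(N)=0$, we have $\dot u=u\,\kappa(\dot\gamma_K)$, and so
\begin{align*}
\nabla_{\dot\gamma_K}s(t)=u(t)\,(\nabla+\kappa)_{\dot\gamma_K}s_K.
\end{align*}
By \eqref{eq:parallel}, \eqref{eq:flow}, and Lemma~\ref{lem:error}, the integral of the norm of the right side tends to $0$ in probability on $\mathcal U$. Since $s(0)=s_K$ is bounded in probability, Gronwall's inequality for \eqref{eq:ode} shows that for small $t$ the distance from $\gamma_K(t)$ to the orbit of $s_K$ tends to $0$ in probability. The marginal $\Pb$ is fixed, so by Lusin's theorem this passes to the limit and proves (3). \qed

\section{Many orbits have the same half plane}\label{sec:same}

\begin{proposition}\label{prop:same}
Let $p,\epsilon>0$. If $k$ is large, then every set $\Gc$ of backward orbits with $\Pb(\Gc)\ge p$ contains at least $D^ke^{-\epsilon k}$ orbits which have the same half plane and pairwise distinct points $y_k$.
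\end{proposition}

\begin{lemma}\label{lem:components}
The number of components of $S$ which meet $\{\Lambda\ge e^{-A_0k}\}$ is $e^{o(k)}$.
\end{lemma}

\begin{proof}
Cover $\partial\Omega$ by $\lesssim e^{2n\epsilon k}$ coordinate cubes of side $e^{-\epsilon k}$. On each cube, $\Lambda$ is within $\frac13e^{-A_0k}$ of a Taylor polynomial $q$ whose degree is independent of $k$. The set $\{q>\frac12e^{-A_0k}\}$ lies in $S$ and contains the part of $\{\Lambda\ge e^{-A_0k}\}$ in the cube. Now apply (P3).
\end{proof}

\begin{lemma}\label{lem:classes}
For almost every $y\in S$, the number of distinct measures $m_x$ with $x\in f^{-k}(y)$ is $e^{o(k)}$.
\end{lemma}

\begin{proof}
We may assume that $y$ lies in no $\Sigma_k$. Let $\Gamma\subset\operatorname{PGL}(\Ac_y)$ be the image of the holonomy group of $\nabla$. Since $\Sigma_k$ has Hausdorff codimension at least two, every loop at $y$ is a $C^1$ limit of loops which avoid $\Sigma_k$. These lift through $f^k$ to paths in $S$. So by Theorem~\ref{thm:measure}(1), $\Gamma$ permutes the finite set $\{m_x:x\in f^{-k}(y)\}$.

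The stabilizer of a probability measure on a real projective space is a real algebraic group~\cite[Theorem 3.2.4]{Z84}. So the Zariski closure of $\Gamma$ also permutes this set, and its identity component acts trivially. Hence the size of each $\Gamma$-orbit is at most the number of components of this closure, which does not depend on $k$.

If $x,x'\in f^{-k}(y)$ lie in the same component of $S$, then $m_x$ and $m_{x'}$ lie in the same $\Gamma$-orbit, again by Theorem~\ref{thm:measure}(1). Finally, by \eqref{eq:lower} and the Borel-Cantelli lemma, $\Lambda\ge e^{-A_0k}$ on all of $f^{-k}(y)$ for almost every $y$ and large $k$. So Lemma~\ref{lem:components} bounds the number of orbits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:same}]
For large $k$ there is a typical $y$ with $\Pb(\Gc\mid y_0=y)\ge p/2$, over which there are at most $e^{\epsilon k/2}$ distinct measures $m_x$. One of these measures, say $m$, then satisfies
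\begin{align*}
D^ke^{-\epsilon k}\le\sum_{x}\Pb(\Gc\mid y_k=x)=\int\sum_x\mb(\Gc\mid y_k=x,[s])\,dm([s]),
\end{align*}
where the sums are over the $x\in f^{-k}(y)$ with $m_x=m$. So there is a single $[s]$ and at least $D^ke^{-\epsilon k}$ points $x$ with the following property: some $\hat y\in\Gc$ has $y_k=x$, and $(\hat y,[s])$ satisfies Theorem~\ref{thm:measure}(3). The half planes of these orbits agree on a real interval, and hence on the whole upper half plane.
\end{proof}

\section{Fibers away from the boundary}\label{sec:fibers}

Let $Z_k=\{z\in\Omega:J_k(z)=0\}$. We show that a fiber of $f^k$ has few points which are far from both $\partial\Omega$ and $Z_k$, and that typical half planes stay away from $Z_k$.

\begin{proposition}\label{prop:fibers}
There is $a=a(\Omega)$ so that for $0<t<1$ and $0<\eta<t/8$:
\begin{enumerate}
\item $\Vol\{z\in\Omega_t:\dist(z,Z_k)\le\eta\}\lesssim kt^{-a}\eta^2$,
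\item each fiber of $f^k$ has $\lesssim t^{-2n}(kt^{-a}\log(1/\eta))^n$ points $z\in\Omega_t$ with $\dist(z,Z_k)>\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a point of $\partial\Omega$ farthest from the origin, which is a strongly convex point, and move a complex tangent line slightly inward. This gives a family of analytic disks with boundaries in $S$, shrinking to the point. Since $J_k\neq0$ on $S$, the argument principle shows that $J_k$ has no zeros on these disks. Fix a point $z_*\in\Omega$ on one of them. By \eqref{eq:levi} and the minimum principle, $|J_k(z_*)|\ge e^{-Ck}$.

So $u=Ck-\log|J_k|$ is a non-negative superharmonic function with $u(z_*)\lesssim k$. Each $z\in\Omega_t$ is joined to $z_*$ by a Harnack chain of $\lesssim1+\log(1/t)$ balls, and the means of $u$ over consecutive balls are comparable. So the means of $u$ over $B(z,t/2)$ and $B(z,t/4)$ are $\lesssim kt^{-a}$.

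By the Poincar\'e-Lelong formula, the area of $Z_k\cap\Omega_{t/2}$ is then $\lesssim kt^{-a}$, after increasing $a$. Each ball of radius $\eta$ centered on $Z_k$ contains area $\gtrsim\eta^{2n-2}$. So a covering argument gives (1).

The mean of $u$ over spheres about $z$ is a non-negative concave function of the logarithm of the radius. If $\dist(z,Z_k)>\eta$, then its value at radius $\eta$ is $u(z)$. Hence $|J_k(z)|\ge e^{-R}$, where $R=Ckt^{-a}\log(1/\eta)$.

Suppose that $M$ such points map to $w$. As $\|f^k\|_{C^2}\le e^{Ck}$, the inverse function theorem gives $M$ inverse branches of $f^k$ on $B(w,\varrho)$, where $\varrho=e^{-C'R}$. Their images are disjoint and lie in $\Omega_{t/2}$. The plurisubharmonic function $v=\log(1+|f^k-w|^2/\varrho^2)$ satisfies $0\le v\lesssim R$. The Chern-Levine-Nirenberg inequality, applied on balls of radius $\asymp t$, gives
\begin{align*}
M\lesssim\int_{\Omega_{t/2}}(dd^cv)^n\lesssim t^{-2n}R^n. &\qedhere
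\end{align*}
\end{proof}

Fix $0<\epsilon<1$. Put $t=e^{-\epsilon k}$ and $\Delta_k=\{\zeta:|\zeta-3it|<t\}$. If $k$ is a large hyperbolic time, then $\sigma_{\hat y_k}(\Delta_k)\subset\Omega_{3t/2}$ by Proposition~\ref{prop:rescale}.

\begin{lemma}\label{lem:avoid}
There is an integer $M\ge2$ with the following property. Choose $\hat y$ with law $\Pb$, and $\zeta$ uniformly in $\Delta_k$. Then the probability that $k$ is a hyperbolic time and $\dist(\sigma_{\hat y_k}(\zeta),Z_k)\le e^{-Mk}$ tends to $0$.
\end{lemma}

\begin{proof}
Suppose $k$ is a hyperbolic time. Put
\begin{align*}
m=Mk,\qquad x=y_{k+m},\qquad H=h_m(x),\qquad x'=x+\zeta N(x)/H.
\end{align*}
By Proposition~\ref{prop:rescale}, $f^m(x')$ is within $Ce^{-m}$ of $\sigma_{\hat y_k}(\zeta)$. So it suffices to bound the probability that $f^m(x')$ lies in
\begin{align*}
E=\{z\in\Omega_t:\dist(z,Z_k)\le(C+1)e^{-m}\}.
\end{align*}

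By Proposition~\ref{prop:rescale}, every derivative of $\zeta\mapsto J_m(x')$ is $\lesssim H^n$ on $\{|\zeta|\le\rho\}$. By \eqref{eq:lower} we may assume that $|J_m(x)|\ge e^{-Cm}$. So on $\{|\zeta|\le4t\}$ this function is within $e^{-k}|J_m(x)|$ of a polynomial of bounded degree. By (P1), outside a set of probability $o(1)$,
\begin{equation}\label{eq:nocollapse}
|J_m(x')|\ge e^{-k}|J_m(x)|.
\end{equation}

By \eqref{eq:levi} and \eqref{eq:law}, the density of $x$ is
\begin{align*}
D^{-k-m}H_k^n\Lambda(y_k)|J_m(x)|^2/H\le e^{C_0k}D^{-m}|J_m(x)|^2/H,
\end{align*}
where $C_0$ does not depend on $M$. Restrict $H$ to one of its $O(m)$ dyadic ranges. The real part of $\zeta/H$ then lies in an interval of length $\lesssim t/H$. When it is fixed, $(x,\operatorname{Im}\zeta/H)\mapsto x'$ is an embedding with Jacobian $\asymp1$. So the product of $dA$ with the uniform law on $\Delta_k$ pushes forward to a measure $\lesssim(H/t)\,d\Vol$. Hence the probability that \eqref{eq:nocollapse} holds and $f^m(x')\in E$ is
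\begin{align*}
\lesssim\frac mte^{(C_0+2)k}D^{-m}\int_{f^{-m}(E)}|J_m|^2\,d\Vol=\frac mte^{(C_0+2)k}\Vol(E).
\end{align*}
By Proposition~\ref{prop:fibers}, $\Vol(E)\lesssim kt^{-a}e^{-2Mk}$. So this tends to $0$ when $M$ is large.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Keep $\epsilon$, $t$, and $M$ as above, and let $\eta=e^{-Mk}$. Call $\zeta\in\Delta_k$ \emph{good} for $\hat y$ if $\dist(\sigma_{\hat y_k}(\zeta),Z_k)>\eta$. Let $\Gc_k$ be the set of backward orbits for which $k$ is a hyperbolic time and at least half of $\Delta_k$ is good. By Proposition~\ref{prop:hyp} and Lemma~\ref{lem:avoid}, $\Pb(\Gc_k)$ is bounded below along a sequence $k\to\infty$.

For large $k$ in this sequence, Proposition~\ref{prop:same} gives $D^ke^{-\epsilon k}$ orbits in $\Gc_k$ with distinct points $y_k$ and a common half plane $\sigma$. There are $O(k)$ dyadic ranges for $H_k$, so we may keep $\gtrsim D^ke^{-\epsilon k}/k$ of these orbits with $H\le H_k<2H$ for a single $H$. For each of them, the set $\{H_k\zeta:\zeta\text{ is good}\}$ has area at least $\pi H^2t^2/2$ and lies in the disk $\{|\omega|<8Ht\}$. So some $\omega$ belongs to a fixed proportion of these sets.

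By \eqref{eq:equiv}, the corresponding points $\sigma_{\hat y_k}(\omega/H_k)$ all lie in the fiber of $f^k$ over $\sigma(\omega)$. They belong to $\Omega_t$ and have distance more than $\eta$ from $Z_k$. They are also distinct. Indeed, two lifts of $\sigma$ which agree at a non-critical point of $f^k$ agree near that point, hence on the closed half plane. Their values at $0$ are the points $y_k$.

Now Proposition~\ref{prop:fibers} gives
\begin{align*}
D^ke^{-\epsilon k}/k\lesssim k^{2n}e^{(a+2)n\epsilon k}
\end{align*}
for infinitely many $k$. So $\log D\le(1+(a+2)n)\epsilon$. Since $\epsilon$ was arbitrary, this contradicts $D\ge2$. Thus the original map $f$ has degree one, and is an automorphism. \qed

\begin{thebibliography}{CPS01}

\bibitem[Ale77]{A77} H.~Alexander, Proper holomorphic mappings in $\Cb^n$, \emph{Indiana Univ. Math. J.} 26 (1977).

\bibitem[Bar82]{B82} D.~Barrett, Regularity of the Bergman projection on domains with transverse symmetries, \emph{Math. Ann.} 258 (1982).

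\bibitem[BB82]{BB82} E.~Bedford and S.~Bell, Proper self-maps of weakly pseudoconvex domains, \emph{Math. Ann.} 261 (1982).

\bibitem[BC82]{BC82} S.~Bell and D.~Catlin, Boundary regularity of proper holomorphic mappings, \emph{Duke Math. J.} 49 (1982).

\bibitem[BD99]{BD99} J.-Y.~Briend and J.~Duval, Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\Cb P^k$, \emph{Acta Math.} 182 (1999).

\bibitem[Ber98]{B98} F.~Berteloot, Holomorphic vector fields and proper holomorphic self-maps of Reinhardt domains, \emph{Ark. Mat.} 36 (1998).

\bibitem[BG73]{BG73} Yu.~Brudnyi and M.~Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR-Izv.} 7 (1973).

\bibitem[BS91]{BS91} H.~Boas and E.~Straube, Sobolev estimates for the $\overline\partial$-Neumann operator on domains in $\Cb^n$ admitting a defining function that is plurisubharmonic on the boundary, \emph{Math. Z.} 206 (1991).

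\bibitem[BS93]{BS93} H.~Boas and E.~Straube, De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\overline\partial$-Neumann problem, \emph{J. Geom. Anal.} 3 (1993).

\bibitem[\v{C}ap08]{C08} A.~\v{C}ap, Infinitesimal automorphisms and deformations of parabolic geometries, \emph{J. Eur. Math. Soc.} 10 (2008).

\bibitem[Cat84]{C84} D.~Catlin, Global regularity of the $\overline\partial$-Neumann problem, \emph{Proc. Sympos. Pure Math.} 41 (1984).

\bibitem[CM74]{CM74} S.~S.~Chern and J.~Moser, Real hypersurfaces in complex manifolds, \emph{Acta Math.} 133 (1974).

\bibitem[CPS01]{CPS01} B.~Coupet, Y.~Pan, and A.~Sukhov, Proper holomorphic self-maps of quasi-circular domains in $\Cb^2$, \emph{Nagoya Math. J.} 164 (2001).

\bibitem[DF77]{DF77} K.~Diederich and J.~E.~Forn{\ae}ss, Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions, \emph{Invent. Math.} 39 (1977).

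\bibitem[DF82]{DF82} K.~Diederich and J.~E.~Forn{\ae}ss, Boundary regularity of proper holomorphic mappings, \emph{Invent. Math.} 67 (1982).

\bibitem[Fed69]{F69} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[For78]{F78} J.~E.~Forn{\ae}ss, Biholomorphic mappings between weakly pseudoconvex domains, \emph{Pacific J. Math.} 74 (1978).

\bibitem[Gro88]{G88} M.~Gromov, Rigid transformations groups, in \emph{G\'eom\'etrie diff\'erentielle}, Hermann, 1988.

\bibitem[Jan15]{J15} J.~Janardhanan, Proper holomorphic mappings of balanced domains in $\Cb^n$, \emph{Math. Z.} 280 (2015).

\bibitem[Mil64]{M64} J.~Milnor, On the Betti numbers of real varieties, \emph{Proc. Amer. Math. Soc.} 15 (1964).

\bibitem[Ops05]{O06} E.~Opshtein, Dynamique des applications holomorphes propres de domaines r\'eguliers et probl\`eme de l'injectivit\'e, arXiv:math/0501293.

\bibitem[Ops08]{O08} E.~Opshtein, A Wong-Rosay type theorem for proper holomorphic self-maps, arXiv:0809.3335.

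\bibitem[Pin78]{P78} S.~Pinchuk, Proper holomorphic mappings of strictly pseudoconvex domains, \emph{Dokl. Akad. Nauk SSSR} 241 (1978).

\bibitem[Pli72]{P72} V.~Pliss, On a conjecture of Smale, \emph{Differ. Uravn.} 8 (1972).

\bibitem[PSS17]{PSS17} S.~Pinchuk, R.~Shafikov, and A.~Sukhov, Some aspects of holomorphic mappings: a survey, \emph{Proc. Steklov Inst. Math.} 298 (2017).

\bibitem[Rok67]{R67} V.~Rokhlin, Lectures on the entropy theory of measure-preserving transformations, \emph{Russian Math. Surveys} 22 (1967).

\bibitem[Rue78]{R78} D.~Ruelle, An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Brasil. Mat.} 9 (1978).

\bibitem[Yom87]{Y87} Y.~Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\bibitem[Zim17]{Z17} A.~M.~Zimmer, Characterizing domains by the limit set of their automorphism group, \emph{Adv. Math.} 308 (2017).

\bibitem[Zim84]{Z84} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

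\end{thebibliography}

\end{document}
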